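\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[]{Christodoulou's naked singularities: smooth instability and a co-dimension one threshold for collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study Christodoulou's $k$-self-similar naked singularities of the spherically symmetric Einstein--scalar field system. For every $0<k^2<\frac13$ we prove that the linearized flow has a growing mode and that the solution is nonlinearly unstable under arbitrarily small smooth perturbations. This answers in the negative the question whether these solutions are stable in their own regularity class. For small $k$ it contradicts a recently announced stability theorem. For small $k$ we also show that there is exactly one unstable mode and that the solution is stable in co-dimension one. Its stable manifold is a threshold for gravitational collapse. For a class of asymptotically flat $C^{1,\alpha}$ data, solutions on one side form trapped surfaces, solutions on the other side disperse, and solutions on the threshold form naked singularities.
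\end{abstract}
\maketitle

\section{Introduction}
We consider spherically symmetric solutions of the Einstein--scalar field system
\begin{equation}\label{ESF}
\mathrm{Ric}(\mb g)=2\,d\phi\otimes d\phi,\qquad \Box_{\mb g}\phi=0
\end{equation}
in $3+1$ dimensions. We write $r$ for the area radius, $m$ for the Hawking mass, and $\mu=2m/r$. Initial data consist of a function $\phi(r)$ on an outgoing light cone $C_0$ with vertex at the center. The system is invariant under rescaling $\mb g$ and adding constants to $\phi$.

For $0<k^2<\frac13$, Christodoulou \cite{C94} constructed solutions with a naked singularity. Near the singular point they have a homothety $K$ with $\mc L_K\mb g=2\mb g$ and $K\phi=-k$. We take $k>0$ and scale so that the past light cone of the singular point meets $C_0$ at $r=1$. The data $\phi_k$ are then smooth on $[0,1)$ and have a cusp at $r=1$:
\[
\partial_r^2(r\phi_k)>0,\qquad \partial_r^2(r\phi_k)\sim c_k(1-r)^{\alpha-1},\qquad \alpha:=\frac{k^2}{1-k^2},\quad c_k>0,
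\]
see Lemma \ref{background}. Thus $\phi_k$ is of class $C^{1,\alpha}$.

These solutions are unstable under perturbations that are rougher than $\phi_k$, see \cite{C99,LL18,L25}. They are stable under suitably small and regular perturbations supported in $r\geq1$, see \cite{S22}. The remaining case is that of perturbations which are at least as regular as $\phi_k$ and change the interior $r<1$. The preprints \cite{SZ26,Z26} assert stability in this case for small $k$, and \cite{Z26} poses the extension to all $0<k^2<\frac13$ as an open problem. We show that stability fails for every $k$ in this range. For small $k$ we determine what happens instead.

\subsection{Statement of the Main Results}
For $\varphi$ with $r\varphi\in C^2[0,1)$ we set
\[
\|\varphi\|:=\sup_{0\leq r<1}\frac{|\partial_r^2(r\varphi)|}{\partial_r^2(r\phi_k)} .
\]
This is a norm modulo constants, at exactly the regularity of $\phi_k$. Given a solution, let $\underline C$ be the ingoing cone issuing from the sphere $r=1$ of $C_0$. If an outgoing cone $C$ meets $\underline C$ at radius $r_C$, let $\phi_C(\rho)$ be the value of $\phi$ on $C$ at $r=\rho\,r_C$, and put
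\[
\mc D(C):=\|\phi_C-\phi_k\|.
\]
This distance to Christodoulou's solution is independent of coordinates and invariant under the symmetries of \eqref{ESF}.

\begin{theorem}\label{instability}
Let $0<k^2<\frac13$. There are $\delta>0$ and a proper subspace $\mc Z\subset C^\infty[0,1]$ of finite co-dimension with the following property. If $Y\in C^\infty[0,1]\setminus\mc Z$ and $\varepsilon\neq0$ is sufficiently small, then the solution with data $\phi_k+\varepsilon Y$ contains an outgoing cone $C$ with $\mc D(C)>\delta$.
\end{theorem}

To state the conditional stability result we need an adjustment term. Let $\chi:[0,1]\to[0,1]$ be continuous and non-increasing with $\chi=1$ on $[0,\frac9{10}]$. Define $Y_\chi$ by
\[
\partial_r^2(rY_\chi)=\chi\,\partial_r^2(r\phi_k),\qquad Y_\chi(0)=\phi_k(0).
\]
For $\chi\equiv1$ we get $Y_\chi=\phi_k$. If $\chi$ is smooth and vanishes near $1$, then $Y_\chi\in C^\infty[0,1]$.

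\begin{theorem}\label{threshold}
There are $k_0,\beta_0>0$ such that for $0<k\leq k_0$ and $\chi$ as above the following holds. There exist $\delta>0$ and a Lipschitz function $\beta_*:\{\|\varphi\|\leq\delta\}\to(-\beta_0,\beta_0)$ with $\beta_*(0)=0$ such that the solution with data
\begin{equation}\label{data}
\phi_k+\varphi+\beta Y_\chi,\qquad \|\varphi\|\leq\delta,\quad|\beta|\leq\beta_0,
\end{equation}
behaves as follows.
\begin{enumerate}
\item If $\beta>\beta_*(\varphi)$, a trapped surface forms.
\item If $\beta=\beta_*(\varphi)$, the solution exists in the past of $\underline C$ up to the tip $\mc O$ of $\underline C$, and $\sup_C\mc D(C)\leq C_k\|\varphi\|$. Along $\underline C$ we have $\mu\simeq k^2$. Along the center, $\phi\to\infty$ in finite proper time. If $(1-r)^{1-\alpha}\partial_r^2(r\varphi)$ has a limit at $r=1$, then $\mc D(C)\to0$ as $C$ approaches $\mc O$.
\item If $\beta<\beta_*(\varphi)$, the solution exists in the past of $\underline C$ up to $\mc O$. There, both $\sup_C\mu$ and the total variation of $\partial_r(r\phi)$ on $C$ tend to zero as $C$ approaches $\mc O$.
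\end{enumerate}
\end{theorem}

In particular, an arbitrarily small smooth perturbation of $\phi_k$ produces a trapped surface. To pass beyond the light cone we continue the data to $r>1$ and put $h_0(v):=\partial_r(r\phi)|_{r=1+v}$. We assume that $h_0$ is continuous, $C^1$ for $v\neq0$, and constant for large $v$, so that the data are asymptotically flat. We also assume
\begin{equation}\label{ext}
|vh_0'(v)|\leq10k\min\{v,v^{-1}\}^{\alpha}\quad(v>0),\qquad |h_0(v)-h_0(-v)|\leq10kv^\alpha\quad(0<v\leq1).
\end{equation}

\begin{theorem}\label{global}
In the setting of Theorem \ref{threshold}, assume \eqref{ext}.
\begin{enumerate}
\item If $\beta=\beta_*(\varphi)$, the development contains no trapped surface and has an incomplete future null infinity. Thus $\mc O$ is a naked singularity.
\item If $\beta<\beta_*(\varphi)$, the solution continues through $\mc O$ to a global solution without trapped surfaces. The metric is continuous and uniformly equivalent to the Minkowski metric, $\partial_r(r\phi)$ has uniformly bounded variation on outgoing cones, and $\sup_C\mu\to0$ as $C$ tends to future infinity.
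\end{enumerate}
\end{theorem}

For example, reflect $\partial_r(r\phi_k)$ evenly about $r=1$, continue it to a constant for large $r$, and call the resulting data $\phi_0$. For small $k$ and $|\beta|\leq\beta_0$, the data $(1+\beta)\phi_0$ disperse if $\beta<0$, form a naked singularity if $\beta=0$, and form a trapped surface if $\beta>0$.

\begin{remark}\label{mechanism}
\textit{The mechanism.} The cusp travels along $\underline C$, where it is amplified by the blue-shift. A stronger cusp carries more energy into the center, which increases the blue-shift in turn. For small $k$, the scale-invariant amplitude $\kappa$ of the solution obeys, up to controlled errors,
\[
\dot\kappa=\kappa(\kappa^2-k^2)
\]
in logarithmic time, see Equation \eqref{yeq}. Christodoulou's solution is the repelling equilibrium $\kappa=k$. Accordingly, the unstable eigenvalue is $2k^2+O(k^4)$.
\end{remark}

\begin{remark}
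\textit{Relation to \cite{SZ26,Z26}.} Theorem \ref{threshold} is incompatible with the main theorem of \cite{Z26}. That theorem implies, as is stated there, that $(1+\beta)\phi_k$ leads to a naked singularity for all small $\beta$. We have not located the source of the discrepancy, and we use no estimate from those papers. We only note that, for small $k$, the growing mode changes the amplitude of the cusp and is therefore no smoother than $\phi_k$. Smooth perturbations nevertheless excite it, by Lemma \ref{projection}.
\end{remark}

\begin{remark}
\textit{Limits of the results.} For $k$ not small we do not count the unstable modes or determine the fate of the perturbed solutions. The data \eqref{data} are not smooth, so the critical solution here is not the one observed by Choptuik. For the same reason, regularity at $\mc O$ in Theorem \ref{global}(2) is meant in the bounded variation sense of \cite{C93}. The curvature need not be bounded there.
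\end{remark}

\subsection{Further results and discussion of related problems}
Our strategy is adapted from Chen, Donninger, Glogi\'c, McNulty and Sch\"orkhuber \cite{CDGMS}, who proved co-dimension one stable blowup for the quadratic wave equation. They isolate the genuine instability in similarity coordinates and show that a truncated mode has a non-vanishing Riesz projection. They then use it to adjust the data and follow the solution beyond the light cone. We do the same with outgoing null cones in place of hyperboloids. As the profile is not explicit, we find the eigenvalue by a sign change of an Evans function, in the spirit of \cite{PW92}. The variables we use are those of \cite{C86}.

Threshold behavior for \eqref{ESF} was discovered numerically by Choptuik \cite{Ch93}, see the review \cite{GHM25}. His critical solution was constructed with computer assistance in \cite{RT19}. A local version of critical collapse in $2+1$ dimensions is established in \cite{CC26}. We know of no earlier proof, for \eqref{ESF}, that a naked singularity separates dispersion from collapse. The free wave equation on Christodoulou's interior was studied in \cite{S24}. It does not see the feedback of Remark \ref{mechanism}.

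\subsection{Notation and function spaces}
We write $a\lesssim b$ for $a\leq Cb$, and $a\simeq b$ if also $b\lesssim a$. In Sections \ref{linear} and \ref{nonlinear} constants may depend on $k$, except in Proposition \ref{small k}. Elsewhere they are absolute unless stated otherwise. Let $\mc E$ be the space of continuous $f$ on $[0,\infty)$ with $e^{x/8}f(x)\to0$, normed by $\sup e^{x/8}|f|$. We set
\[
\mc X:=(\C\oplus\mc E)\times\mc E,
\]
where $\C$ stands for the constant functions.

\subsection{Short overview of the paper}
Section \ref{similarity} rewrites \eqref{ESF} as a semilinear transport system with Christodoulou's solution as an equilibrium. Section \ref{linear} produces the unstable eigenvalue. Theorems \ref{instability}, \ref{threshold} and \ref{global} are proved in Sections \ref{nonlinear}, \ref{Sec:threshold} and \ref{Sec:exterior}, respectively.

\section{The Einstein--Scalar Field System in Similarity Coordinates}\label{similarity}
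\subsection{The reduced equations}
Let $V$ label the ingoing cones, increasing to the future. Give each outgoing cone the label $U$ of the ingoing cone that ends at its vertex, so that the center is $\{U=V\}$. Put
\[
h=\partial_r(r\phi),\qquad\lambda=\partial_Vr,\qquad H=\partial_Vh,\qquad\lambda_c=\lambda(U,U),\qquad a=\lambda/r,
\]
where $\partial_r$ is taken along outgoing cones. On each such cone, $\lambda$ and $H$ determine
\[
r=\int_U^V\lambda,\qquad\theta=\frac1r\int_U^VrH=h-\phi,\qquad g=\exp\int_U^Va\theta^2,\qquad\bar g=\frac1r\int_U^V\lambda g,
\]
\[
\Gamma=\frac{\lambda_c}{r}(g-\bar g)=\frac{\lambda_c}{r^2}\int_U^V\lambda g\theta^2,\qquad
\Sigma=\theta(\partial_V\Gamma-a\Gamma)=a\theta\Big(\frac{\lambda_cg\theta^2}{r}-3\Gamma\Big).
\]
By \cite{C86}, written along the ingoing characteristics, \eqref{ESF} is equivalent to
\[
\partial_U\lambda=-\Gamma\lambda,\qquad\partial_Uh=\Gamma\theta,\qquad\mb g=-4\lambda_cg\lambda\,dU\,dV+r^2\mb g_{\mathbb S^2}.
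\]
Since $\partial_V\theta=H-a\theta$, we obtain the closed system
\begin{equation}\label{system}
\partial_U\lambda=-\Gamma\lambda,\qquad\partial_U(\lambda H)=\lambda\Sigma .
\end{equation}
Conversely, $h$ is recovered from a solution of \eqref{system} by requiring $\partial_Uh=0$ at the center. We also record
\begin{equation}\label{identities}
\partial_Ur=-\lambda_c\bar g,\qquad\lambda_c\partial_V\bar g=\lambda\Gamma,\qquad1-\mu=\frac{\bar g}{g},\qquad2\partial_rm=(1-\mu)\theta^2 .
\end{equation}
All these formulas are invariant under relabeling the cones.

\subsection{Similarity variables}
We choose labels with $C_0=\{U=0\}$ and $\underline C=\{V=\infty\}$. We set $x=V-U$ and define $z=(p,w)$ by
\[
\lambda=e^{-U}e^{-(1-k^2)x+p},\qquad H=ke^{-k^2x-p}w,\qquad\text{so that}\quad\lambda H=ke^{-V}w .
\]
In the variables $(U,x)$, Equation \eqref{system} becomes
\begin{equation}\label{evolution}
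\partial_Uz=\partial_xz+\mb F(z),\qquad\mb F(z)=(k^2-\Gamma,\,F_2),\qquad F_2=k^{-1}e^{k^2x+p}\Sigma .
\end{equation}
Rescaling the metric acts by $(p,w)\mapsto(p+\sigma,e^\sigma w)$.

It is useful to split off a constant from $p$. If $p=q-y$ with $y$ constant and $\kappa=ke^y$, then, up to an irrelevant constant factor in $\lambda$,
\begin{equation}\label{kappa}
\lambda=e^{-(1-k^2)x+q},\qquad H=\kappa e^{-k^2x-q}w,\qquad F_2=\kappa^{-1}e^{k^2x+q}\Sigma .
\end{equation}

\begin{lemma}\label{nonlinearity}
Fix $B>0$. Let $q,w$ be continuous with $|q|,|w|<B$ and $|\Im q|<1$, and let $|\kappa|<1$. Then $\kappa^{-2}\Gamma$ and $\kappa^{-2}F_2$, computed from \eqref{kappa}, are holomorphic in $(q,w,\kappa^2)$. They are $O(x)$ as $x\to0$, and
\begin{equation}\label{Fbound}
|\partial_x\Gamma|+|F_2|\leq C_B|\kappa|^2e^{-x/4}.
\end{equation}
Their values at $x$ depend only on $(q,w)|_{[0,x]}$. In \eqref{Fbound}, the bound on $w$ may be replaced by the same bound on $w^*(x):=\sup_{x'\leq x}\frac1{x'}\int_0^{x'}|w|$.
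\end{lemma}
\begin{proof}
We have $|r|\simeq\min\{x,1\}$, hence $|\theta|\lesssim|\kappa|\,x\,w^*(x)$. This is the only way in which $w$ enters. It follows that $|\log g|\lesssim|\kappa|^2$ and $|\Gamma|\lesssim|\kappa|^2\min\{x,1\}$. Therefore
\[
|\partial_x\Gamma|\lesssim|\kappa|^2(1+x)^2e^{-(1-k^2)x},\qquad|\Sigma|\lesssim|\kappa|^3x(1+x)^2e^{-(1-k^2)x}.
\]
Now use $1-2k^2>\frac13$.
\end{proof}

By Cauchy's estimates, the derivatives with respect to $(q,w)$ obey \eqref{Fbound} as well. In particular $\mb F$ is a smooth map from bounded continuous functions to $\mc X$. Integrating along $V=\mathrm{const}$, we see that \eqref{evolution} is locally well-posed in the supremum norm, with continuous dependence on the data. A solution continues as long as it stays bounded. We write $\Gamma_\infty=\lim_{x\to\infty}\Gamma$.

\subsection{Christodoulou's solution}
The $k$-self-similar solutions are the equilibria $z'=-\mb F(z)$ with $H(0)=k$. This is a Volterra equation, so its solution is unique up to scaling.

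\begin{lemma}\label{background}
For $0<k^2<\frac13$ there is an equilibrium $z_k=(p_k,w_k)$ on $[0,\infty)$ with $H(0)=k$ and $r(\infty)=1$. It satisfies $z_k=(0,1)+O(k^2)$ uniformly in $x$, and $\Gamma_\infty=k^2$. Moreover, $z_k$ has a limit at infinity, $\theta>0$ for $x>0$, and $\inf w_k>0$.
\end{lemma}
\begin{proof}
The equilibrium equations read $\lambda'=(\Gamma-1)\lambda$ and $H'=-\Gamma H-\Sigma=-(\Gamma\theta)'$. Hence $H=k-\Gamma\theta$, and $\lambda_c\bar g=r+\lambda$ by \eqref{identities}. This gives
\[
a'=-a(1+a-\Gamma),\qquad\theta'=k-(\Gamma+a)\theta,\qquad\Gamma'=a\big((1+a+\Gamma)\theta^2-2\Gamma\big).
\]
These equations show that $E=\Gamma-k^2+a\theta(\theta+2k)$ satisfies $E'=-2aE$. So $r^2E$ is constant, and it vanishes at $x=0$. Thus
\begin{equation}\label{integral}
\Gamma=k^2-a\theta(\theta+2k).
\end{equation}
Since $\theta'=k$ wherever $\theta=0$ and $x>0$, we have $\theta>0$. Consequently,
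\[
0\leq\Gamma\leq k^2,\qquad\theta\leq kx,\qquad e^{-x}\leq\lambda/\lambda_c\leq e^{-(1-k^2)x}.
\]
The solution is therefore global, and we can scale it so that $r(\infty)=1$. By \eqref{integral} and the proof of Lemma \ref{nonlinearity}, $|z_k'|\lesssim k^2e^{-x/4}$. This gives all claims except the last.

For the last claim put $Z=1-k\theta-\frac2ka\theta(1+k\theta)$. The equations for $a$ and $\theta$, together with \eqref{integral}, give
\[
Z'=-\Big(k^2+2a+\frac{ka\theta(1-2k\theta-\theta^2)}{1+k\theta}\Big)Z+(1-3k^2)\frac{2a\theta(1+2k\theta)}{k(1+k\theta)} .
\]
The last term is positive because $k^2<\frac13$. The integrating factor is comparable to $r^2e^{k^2x}$ and vanishes at $x=0$. Hence $Z>0$ for $x>0$, and $\liminf_{x\to\infty}e^{k^2x}Z>0$. Finally,
\[
H=k(1-k\theta)+a\theta^2(\theta+2k)\geq kZ,
\]
and $w_k=k^{-1}e^{k^2x+p_k}H$.
\end{proof}

Quantities of this solution carry a subscript $k$. From now on we label the ingoing cones by requiring $r=r_k(V)$ on $C_0$. Since $\lambda H=\lambda^2\partial_rh$, the data $\phi_k+\varphi$ correspond to
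\begin{equation}\label{initial}
z(0)=z_k+(0,\omega_\varphi),\qquad\omega_\varphi=w_k\,\frac{\partial_r^2(r\varphi)}{\partial_r^2(r\phi_k)}\bigg|_{r=r_k(x)} .
\end{equation}
If $Y\in C^\infty[0,1]$, then $\omega_Y=O(e^{-(1-2k^2)x})$ lies in $\mc E$. Such $\omega_Y$ are dense in $\mc E$.

\section{Linear Stability Analysis}\label{linear}
\subsection{Well-Posedness of the Linearized Evolution}
Let $\mb L'$ be the derivative of $\mb F$ at $z_k$, and let $\mb L=\partial_x+\mb L'$ on $\mc X$. We write perturbations as $\zeta=(\pi,\omega)$. We denote by $\Gamma_\zeta,\theta_\zeta,\dots$ the derivatives of $\Gamma,\theta,\dots$ at $z_k$ in the direction $\zeta$. Lemma \ref{nonlinearity} gives $\Gamma_\zeta(0)=0$ and
\begin{equation}\label{Lbound}
|\partial_x\Gamma_\zeta(x)|+|(\mb L'\zeta)_2(x)|\lesssim e^{-x/4}\Big(\sup_{[0,x]}|\pi|+\omega^*(x)\Big).
\end{equation}

\begin{lemma}\label{semigroup}
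The operator $\mb L$ generates a strongly continuous semigroup $\mb S(U)$ on $\mc X$ with essential growth bound at most $-\frac18$.
\end{lemma}
\begin{proof}
The operator $\partial_x$ generates the left shift, which has norm $e^{-U/8}$ on $\mc E$. Write $\mb L'=\mb M+\mb K$, where $\mb M\zeta=(0,2F_2(z_k)\pi)$ comes from the factor $e^{2p(x)}$ in $F_2$. The semigroup generated by $\partial_x+\mb M$ is
\[
(\pi,\omega)\mapsto\Big(\pi(U+x),\ \omega(U+x)+2\pi(U+x)\int_x^{U+x}F_2(z_k)\Big).
\]
It is $O(e^{-U/8})$ on the invariant subspace $\mc E\times\mc E$, which has co-dimension one.

The operator $\mb K$ involves $\zeta$ only through integrals and through $\pi(0)$. For $\zeta$ in the unit ball, the functions $\mb K\zeta$ are uniformly $O(x)$ at zero and uniformly Lipschitz on compact subsets of $(0,\infty)$. They are within $O(e^{-x/4})$ of their limits at infinity. So $\mb K$ is compact. Compact perturbations of the generator do not change the essential growth bound \cite[Proposition IV.2.12]{EN00}.
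\end{proof}

\subsection{Spectral Analysis}
\begin{proposition}\label{eigenvalue}
For every $0<k^2<\frac13$, the operator $\mb L$ has a real eigenvalue $\Lambda_k>0$.
\end{proposition}
\begin{proof}
\textit{Step 1: Shooting from the center.} For $\Lambda\geq0$ and $\zeta_0\in\R^2$, the Volterra problem
\[
\zeta'=\Lambda\zeta-\mb L'\zeta,\qquad\zeta(0)=\zeta_0
\]
has a unique solution on $[0,\infty)$, which depends continuously on $\Lambda$. Put $\eta=e^{-\Lambda x}\zeta$ and $N(x)=\sup_{[0,x]}|\eta|$. Then $\eta_1'=e^{-\Lambda x}\Gamma_\zeta$, and \eqref{Lbound} gives
\begin{equation}\label{eta}
|\eta_1'(x)|\lesssim\int_0^xe^{-\Lambda(x-x')}e^{-x'/4}N(x')\,dx',\qquad|\eta_2'(x)|\lesssim e^{-x/4}N(x).
\end{equation}
By Gronwall's inequality, $N(x)\lesssim(1+x)|\zeta_0|$ uniformly in $\Lambda\geq0$. For $\Lambda>0$ the function $\eta'$ is therefore integrable, and $A(\Lambda)\zeta_0:=\eta(\infty)$ defines a real $2\times2$ matrix.

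An integration by parts gives
\[
B(\Lambda)\zeta_0:=\big(\Lambda\eta_1(\infty),\eta_2(\infty)\big)
=\Big(\Lambda\pi(0)+\int_0^\infty e^{-\Lambda x}\partial_x\Gamma_\zeta,\ \ \omega(0)-\int_0^\infty e^{-\Lambda x}(\mb L'\zeta)_2\Big).
\]
Both integrands are $O((1+x)e^{-x/4})$ uniformly in $\Lambda$. So $B$ extends continuously to $\Lambda=0$, with
\[
B(0)\zeta_0=\big(\Gamma_\zeta(\infty),\omega(\infty)\big),\qquad\det B(\Lambda)=\Lambda\det A(\Lambda).
\]

\textit{Step 2: Large $\Lambda$.} For $\Lambda\geq1$, Equation \eqref{eta} shows that $|\eta|\lesssim|\zeta_0|$ and $|\eta_1-\eta_1(0)|\lesssim|\zeta_0|/\Lambda$. For $\zeta_0=(0,1)$, Equation \eqref{Lbound} then gives
\[
|\eta_2'|\lesssim e^{-x/4}\big(\Lambda^{-1}+\min\{1,(\Lambda x)^{-1}\}\big),
\]
whose integral tends to zero. As $\Lambda\to\infty$, the columns of $A(\Lambda)$ are thus $(1+o(1),O(1))$ and $(o(1),1+o(1))$. Hence $\det A(\Lambda)\to1$.

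\textit{Step 3: The value $\Lambda=0$.} Here we know two solutions. Scaling gives $\zeta^{(1)}=(1,w_k)$, for which $\Gamma_\zeta=0$. Hence
\[
\zeta^{(1)}(0)=(1,w_k(0)),\qquad B(0)\zeta^{(1)}(0)=(0,w_k(\infty)).
\]
Next, solve $z'=-\mb F(z)$ with $z(0)=(p_k(0),(1+\varepsilon)w_k(0))$, and let $\zeta^{(2)}$ be the derivative at $\varepsilon=0$. The derivation of \eqref{integral} used only $\lambda'=(\Gamma-1)\lambda$ and $H+\Gamma\theta=H(0)$. So \eqref{integral} holds for these solutions with $(1+\varepsilon)k$ in place of $k$. We differentiate it at fixed $x$. Since $\zeta^{(2)}=O(1+x)$ and $a$ decays exponentially, $\Gamma_{\zeta^{(2)}}(\infty)=2k^2$. Hence
\[
\zeta^{(2)}(0)=(0,w_k(0)),\qquad B(0)\zeta^{(2)}(0)=(2k^2,*).
\]
By Lemma \ref{background},
\[
\det B(0)=-2k^2\,\frac{w_k(\infty)}{w_k(0)}<0 .
\]

\textit{Step 4: The eigenfunction.} By Steps 2 and 3 there are $\Lambda>0$ and $\zeta_0\neq0$ with $A(\Lambda)\zeta_0=0$. Then
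\[
\zeta(x)=\int_x^\infty e^{-\Lambda(x'-x)}\mb L'\zeta(x')\,dx'.
\]
Suppose $|\zeta|\lesssim e^{\nu x}$ with $0<\nu\leq\Lambda$, which is true for $\nu=\Lambda$. By \eqref{Lbound}, $\mb L'\zeta$ is $O(e^{\nu'x})$ for each $\nu'\in(\max\{\nu-\frac14,0\},\Lambda)$, and hence so is $\zeta$. After finitely many steps we have $|\zeta|\lesssim e^{x/16}$. Then $\mb L'\zeta\in\mc X$, and the formula above shows that $\zeta\in\mc X$ and $\mb L\zeta=\Lambda\zeta$.
\end{proof}

\begin{proposition}\label{small k}
For small $k$, the spectrum of $\mb L$ in $\Re\Lambda\geq-\frac1{16}$ consists of one algebraically simple eigenvalue $\Lambda_k=2k^2+O(k^4)$.
\end{proposition}
\begin{proof}
Write $\zeta=(-y,0)+\tilde\zeta$ with $y\in\C$ and $\tilde\zeta\in\mc E^2$. Apply Lemma \ref{nonlinearity} with $\kappa=ke^y$ and use $\Gamma_\infty(z_k)=k^2$. This shows that $\mb L$ has the block form
\[
\begin{pmatrix}2k^2+O(k^4)&O(k^2)\\O(k^2)&\partial_x+O(k^2)\end{pmatrix}.
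\]
On $\mc E^2$ we have $\|(\Lambda-\partial_x)^{-1}\|\leq16$ for $\Re\Lambda\geq-\frac1{16}$. The Schur complement of $\Lambda-\mb L$ is therefore an analytic function of the form $\Lambda-2k^2+O(k^4)$. Rouch\'e's theorem finishes the proof.
\end{proof}

\subsection{Smooth data excite the instability}
By Lemma \ref{semigroup} and \cite[Corollary IV.2.11, Theorem V.3.1]{EN00}, the spectrum in $\Re\Lambda\geq0$ consists of finitely many eigenvalues of finite algebraic multiplicity. Let $\mb P$ be the Riesz projection onto those with $\Re\Lambda>0$. By the same results there are $0<\nu_1<\nu_2$ such that
\begin{equation}\label{dichotomy}
\|\mb S(U)(\mb I-\mb P)\|\lesssim e^{\nu_1U},\qquad\|\mb S(-U)\mb P\|\lesssim e^{-\nu_2U},\qquad U\geq0 .
\end{equation}

\begin{lemma}\label{projection}
The subspace $\mc Z:=\{Y\in C^\infty[0,1]:\mb P(0,\omega_Y)=0\}$ is proper and has finite co-dimension.
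\end{lemma}
\begin{proof}
The co-dimension is finite because $\mb P$ has finite rank. Let $\psi\neq0$ be a bounded functional with $\psi\circ\mb L=\Lambda_k\psi$, so that $\psi=\psi\circ\mb P$. Suppose that $\mc Z$ is the whole space. By density, $\psi(\pi,\omega)=\psi_1(\pi)$ is then independent of $\omega$. Applying $\psi\circ\mb L=\Lambda_k\psi$ to $\zeta=(0,\omega)$ with $\omega\in C_c^\infty(0,\infty)$ gives $\psi_1(\Gamma_\zeta)=0$.

For such $\zeta$, omitting the subscript $k$, we have
\[
H_\zeta=\frac{\partial_x(r\theta_\zeta)}r,\qquad g_\zeta=2g\int_0^xa\theta\theta_\zeta=\frac{\partial_x(r\bar g_\zeta)}\lambda,\qquad\lambda\Gamma_\zeta=\lambda_c\partial_x\bar g_\zeta .
\]
So we may prescribe $\theta_\zeta\in C_c^\infty(0,\infty)$ arbitrarily. Since $\theta>0$, we may instead prescribe $\bar g_\zeta\in C_c^\infty(0,\infty)$ arbitrarily. The second choice shows that $\psi_1$ annihilates all $\pi\in C_c^\infty(0,\infty)$ with $\int\lambda\pi=0$. Hence
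\[
\psi_1(\pi)=c_1\int_0^\infty\lambda\pi+c_2\pi(0)+c_3\pi(\infty).
\]
The first choice now gives, for all $\theta_\zeta\in C_c^\infty(0,\infty)$,
\[
0=\frac{\psi_1(\Gamma_\zeta)}{\lambda_c}=(c_1-c_3)\bar g_\zeta(\infty)+c_3g_\zeta(\infty)
=2\int_0^\infty a\theta\theta_\zeta\Big((c_1-c_3)\int_x^\infty\lambda g+c_3g(\infty)\Big)dx .
\]
This forces $c_1=c_3=0$. Then $\psi\circ\mb L=\Lambda_k\psi$ reads $c_2\pi'(0)=\Lambda_kc_2\pi(0)$ for all smooth $\pi$ of bounded support. So $c_2=0$, a contradiction.
\end{proof}

\section{Nonlinear Instability}\label{nonlinear}
We first compare $\zeta=z-z_k$ with the invariant distance $\mc D$. This shows that the growth is not a coordinate effect.

\begin{lemma}\label{gauge}
If $\|\zeta(U)\|_\infty$ is small, then $\mc D\lesssim\|\zeta(U)\|_\infty$ on the cone $U$. Conversely, let the data be \eqref{initial} with $\omega_\varphi\in\mc E$. If $\delta$ is small and $\mc D\leq\delta$ on all cones with $U\leq U_1$, then $\|\zeta(U)\|_\infty\lesssim\delta$ for $U\leq U_1$.
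\end{lemma}
\begin{proof}
Let $s=-\log r(U,\infty)$ and $\rho=e^sr$, and define $X$ by $r_k(X)=\rho$. Then $\mc D$ is the supremum of $|\partial_\rho h/(H_k/\lambda_k)(X)-1|$, and $\partial_\rho h=e^{-s}H/\lambda$. The functions $\log\lambda_k$, $\log H_k$ and $\log w_k$ are Lipschitz. If $\zeta$ is small, then $X=x+O(\|\zeta\|_\infty)$, and the first claim follows.

For the converse, regard $\theta,g,\bar g$ as functions of $\rho$. They are determined by $\partial_\rho h$, and $\theta=\theta_k(1+O(\delta))$. Hence $b:=\bar g(\rho)/\bar g(1)$ satisfies $\|b-b_k\|_{C^2[0,1]}\lesssim\delta$. Moreover,
\[
b_k=\rho+\lambda_k(X),\qquad\partial_\rho b_k=\Gamma_k(X),\qquad\lambda_k(X)=(1-k^2)(1-\rho)+O((1-\rho)^2).
\]
By \eqref{identities}, along an ingoing ray we have $d\rho/ds=\rho-b$ and $d\log\lambda/ds=-\partial_\rho b$. With $e(s)=\partial_\rho(b-b_k)|_{\rho=1}$, this gives
\[
\frac{d}{ds}(X+s)=\frac{e(s)}{1-k^2}+O(\delta(1-\rho)),\qquad\frac d{ds}\log\frac{e^s\lambda}{\lambda_k(X)}=O(\delta(1-\rho)).
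\]
Since $dX/ds\leq-\frac12$, we have $\int(1-\rho)\,ds\lesssim1$ along each ray. Initially $X=V$ and $\lambda=\lambda_k(V)$. Therefore
\[
\lambda=e^{-s}\lambda_k(X)e^{O(\delta)},\qquad X+s=V+f(s)+O(\delta),\qquad f(s)=\int_0^s\frac{e}{1-k^2}.
\]
From $\lambda H=e^s\lambda^2\partial_\rho h$ we get $w=e^{V-s-X}w_k(X)e^{O(\delta)}$. As $x\to\infty$, we have $w\to w_k(\infty)>0$ because $\zeta(U)\in\mc X$. So $f=O(\delta)$. Evaluating at the center gives $s=U+O(\delta)$, and then $X=x+O(\delta)$. The formulas for $\lambda$ and $w$ now yield $\zeta=O(\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{instability}]
Let $Y\notin\mc Z$ and $\zeta(0)=\varepsilon(0,\omega_Y)$. By Lemma \ref{nonlinearity},
\[
\zeta(U)=\mb S(U)\zeta(0)+\int_0^U\mb S(U-U')\mb N(\zeta(U'))\,dU',\qquad\|\mb N(\zeta)\|_{\mc X}\lesssim\|\zeta\|_\infty^2 .
\]
Suppose that $\|\zeta(U)\|_\infty\leq\delta_1$ throughout the evolution, with $\delta_1$ small. Then the solution is global. It is bounded in $\mc X$, by \eqref{Fbound} and the decay of the shift on $\mc E$. Hence \eqref{dichotomy} implies
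\[
\mb P\zeta(U)=-\int_U^\infty\mb S(U-U')\mb P\mb N(\zeta(U'))\,dU'.
\]
Fix $\nu\in(\nu_1,\nu_2)$ and put $n=\sup_Ue^{-\nu U}\|\zeta(U)\|_{\mc X}$. The two formulas give $n\lesssim\|\zeta(0)\|_{\mc X}+\delta_1n$. So $n\lesssim\|\zeta(0)\|_{\mc X}$ for a choice of $\delta_1$ that depends only on $k$.

Choose $\sigma\in(0,1)$ with $(1+\sigma)\nu<\nu_2$. Then
\[
|\varepsilon|\,\|\mb P(0,\omega_Y)\|_{\mc X}\lesssim\int_0^\infty e^{-\nu_2U}(ne^{\nu U})^{1+\sigma}dU\lesssim|\varepsilon|^{1+\sigma}\|\omega_Y\|_{\mc E}^{1+\sigma}.
\]
This is false for small $\varepsilon\neq0$. So $\|\zeta(U)\|_\infty>\delta_1$ for some $U$, and Lemma \ref{gauge} gives the theorem.
\end{proof}

\section{The Threshold}\label{Sec:threshold}
We now take $k$ small. We fix a large absolute constant $M$, to be chosen in the proof of Theorem \ref{threshold}(1). We then take $\beta_0$ small and finally $k_0$ small. The data are of the form \eqref{initial} with $|w(0,\cdot)/w_k-1|\leq2\beta_0$.

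\subsection{The amplitude equation}
Put $y(U)=p_k(\infty)-p(U,\infty)$, $q=p+y$ and $\kappa=ke^y$. Write $\Gamma_\infty=\kappa^2Q(q,w,\kappa^2)$, so that $Q(p_k,w_k,k^2)=1$. Equation \eqref{evolution} becomes
\begin{equation}\label{yeq}
\dot y=k^2(e^{2y}Q-1),\qquad(\partial_U-\partial_x)(q,w)=(\Gamma_\infty-\Gamma,F_2),
\end{equation}
with $y(0)=0$ and $q(0,\cdot)=p_k$.

As long as $y\leq\log M$ and $|q|,|w|<2$, the right-hand side of the second equation is $O(M^2k^2e^{-x/4})$. Integrating along rays, a continuity argument gives
\begin{equation}\label{apriori}
|q(U,x)-p_k(x)|+|w(U,x)-w(0,U+x)|\lesssim M^2k^2e^{-x/4},\qquad|Q-1|\leq\tfrac1{100}.
\end{equation}
Since $\dot y\geq-k^2$, the solution exists and satisfies \eqref{apriori} until $y$ reaches $\log M$. In particular,
\begin{equation}\label{exit}
\dot y\geq\tfrac16k^2\quad\text{if }y\geq\tfrac1{10},\qquad\dot y\leq-\tfrac16k^2\quad\text{if }y\leq-\tfrac1{10}.
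\end{equation}
We call a solution \emph{critical} if $|y|<\frac1{10}$ for all $U$.

\subsection{The effect of the adjustment term}
Consider two solutions with $q(0,\cdot)=p_k$, for as long as both satisfy $|y|\leq\frac1{10}$. We denote their differences by $\Delta$ and put $d(U)=\sup_{V\geq U}|\Delta w(0,V)|$. We regard $\chi$ as a function of $V$ via $r=r_k(V)$. It equals $1$ on $[0,2]$, because $r_k(2)=1-e^{-2}+O(k^2)$.

\begin{lemma}\label{difference}
There are $c,C>0$ such that the following hold.
\begin{enumerate}
\item[(a)] Let $\Delta y(0)=0$ and $\Delta w(0,\cdot)=\varepsilon\chi w_k+\omega$ with $\varepsilon\geq0$. If $\varepsilon_1:=ck^2\varepsilon-C\|\omega\|_\infty>0$, then $\Delta y(U)\geq\varepsilon_1e^{k^2U}$ for $U\geq1$.
\item[(b)] If both solutions are critical, with $y(0)$ not necessarily zero, then $\|\Delta z(U)\|_\infty\leq Cd(0)$. If moreover $d(U)\to0$, then $\|\Delta z(U)\|_\infty\to0$.
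\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{yeq} and Lemma \ref{nonlinearity}, the difference $\Delta(q,w)(U,\cdot)$ equals the transported data $(0,\Delta w(0,U+\cdot))$ plus a remainder. The supremum norm of the remainder is at most
\[
n(U):=C_1k^2\int_0^Ue^{-(U-U')/4}\big(|\Delta y|+\|\Delta(q,w)\|_\infty\big)\,dU'.
\]
Thus $\dot n\leq-\frac18n+C_1k^2(|\Delta y|+d)$.

We have $\partial_y(e^{2y}Q)=e^{2y}(2Q+O(k^2))\in[\frac32,\frac52]$. The mean value theorem therefore gives
\[
\Delta\dot y\geq k^2(\vartheta_0\Delta y+\mc B-C_2n),\qquad\vartheta_0\in[\tfrac32,\tfrac52].
\]
Here $\mc B$ is an averaged derivative of $e^{2y}Q$ in the direction of the transported data, so $|\mc B|\lesssim d$. For $\Xi:=\Delta y-8C_2k^2n$ we obtain
\begin{equation}\label{Xi}
\dot\Xi\geq k^2(\vartheta\,\Xi+\mc B-C_3k^2d),\qquad\vartheta(U)\in[1,3].
\end{equation}

(a) Recall that $\Gamma_\infty=\lambda_cr(\infty)^{-2}\int\lambda g\theta^2$, where $\theta>0$ is increasing in $w$ and $g$ is increasing in $\theta$. So the derivative of $Q$ in a non-negative direction $f$ of $w$ is at least $c\min_{[0,1]}f$. Hence
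\[
\mc B\geq c\varepsilon\chi(U+1)-C\|\omega\|_\infty,\qquad d\leq2\varepsilon\chi(U)+\|\omega\|_\infty .
\]
Let $I(U)=\exp(-k^2\int_0^U\vartheta)$. This function is decreasing and $k^2\int_0^\infty I\leq1$. For $U\geq1$ we therefore have
\[
\int_0^UI\chi\leq1+\int_0^UI\chi(\cdot+1),\qquad\int_0^UI\chi(\cdot+1)\geq\tfrac12 .
\]
Integrating \eqref{Xi} from $\Xi(0)=0$ gives $I\Xi\geq c'k^2\varepsilon-C'\|\omega\|_\infty$. Since $\Delta y\geq\Xi$, this proves (a).

(b) The function $d$ is non-increasing and $\dot\Xi\geq k^2(\vartheta\Xi-Cd)$. If $\Xi(U)>Cd(U)$ for some $U$, then $\Xi$ grows exponentially, which is impossible. Exchanging the two solutions as well, we get $|\Delta y|\leq Cd+8C_2k^2n$. Then $\dot n\leq-\frac1{16}n+Ck^2d$, and both claims follow.
\end{proof}

\subsection{Proof of Theorem \ref{threshold}}
\textit{The function $\beta_*$.} Fix $\varphi$. Let $E_\pm$ be the set of $\beta\in[-\beta_0,\beta_0]$ for which $y$ leaves $(-\frac1{10},\frac1{10})$ through $\pm\frac1{10}$. This can only happen at a time $U\geq1$. By \eqref{exit} and continuous dependence, membership in $E_\pm$ is an open condition on $(\beta,\varphi)$.

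For $\varphi=0$, the solution with $\beta=0$ has $y\equiv0$. So $\pm\beta_0\in E_\pm$ by Lemma \ref{difference}(a), and this persists for $\|\varphi\|\leq\delta$. By connectedness, some $\beta_*$ gives a critical solution. Lemma \ref{difference}(a) shows that all larger $\beta$ lie in $E_+$ and all smaller $\beta$ lie in $E_-$. Applied to two critical solutions, it gives
\[
|\beta_*(\varphi_1)-\beta_*(\varphi_2)|\lesssim k^{-2}\|\varphi_1-\varphi_2\|.
\]

\textit{Case (2).} We compare the critical solution with $z_k$. Lemmas \ref{difference}(b) and \ref{gauge} give $\mc D\lesssim\|\varphi\|+|\beta_*|$. If the limit in the statement exists, then $w(0,V)/w_k(V)\to e^\sigma$ for some small $\sigma$. Comparing with the equilibrium $(p_k+\sigma,e^\sigma w_k)$ then gives $\mc D\to0$.

On $\underline C$ we have $\mu=\Gamma r/(\lambda_cg)\simeq k^2$. Along the center, $d\phi/dU=H\simeq k$, while the proper time $2\int\lambda_c\,dU$ is finite.

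\textit{Case (3).} By \eqref{exit}, $y$ decreases at least linearly to $-\infty$. So the solution exists for all $U$, and $\kappa\to0$ exponentially. On the cone $U$ we have $\mu\lesssim\kappa^2$ and $\int|H|\,dx\lesssim\kappa/k^2$, which proves (3). Moreover, $\int_0^\infty\Gamma_\infty\,dU<\infty$.

\textit{Case (1).} We use the following theorem of Christodoulou \cite{C91}, see also \cite{C99}. There are absolute constants $c_0,c_1>0$ with this property. If two spheres on a regular outgoing cone satisfy
\[
0<\Delta_0:=\frac{r_2}{r_1}-1\leq c_0,\qquad\frac{2(m_2-m_1)}{r_2}>c_1\Delta_0\log\frac1{\Delta_0},
\]
then the development contains a trapped surface.

By \eqref{exit}, $y$ reaches $\log M$ at a finite time. On that cone take the spheres $x=k^{-2}$ and $x=k^{-2}+1$. By \eqref{apriori}, $H\gtrsim Mk$ on $[0,k^{-2}+1]$. Between the two spheres we thus have $\theta\gtrsim M/k$, and $\mu\lesssim M^2k^2$ is small. Also $\Delta_0\simeq e^{-1/k^2}$. By \eqref{identities},
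\[
\frac{2(m_2-m_1)}{r_2}\gtrsim\frac{M^2}{k^2}\Delta_0\gtrsim M^2\Delta_0\log\frac1{\Delta_0},
\]
with constants independent of $M$. Choosing $M$ large finishes the proof.\qed

\section{Beyond the Light Cone}\label{Sec:exterior}
Let $\beta\leq\beta_*$, so that $y\leq\frac1{10}$ for all $U$, and assume \eqref{ext}. We relabel the cones by $(u,v)$, with $v=r-1$ on $C_0$ and $u=v$ at the center. Then $C_0=\{u=-1\}$, $\underline C=\{v=0\}$ and $\mc O=(0,0)$. Equation \eqref{system} holds in these labels, with $\lambda=1$ and $H=h_0'$ on $C_0$. For $u<0$ we have $|u|\simeq e^{-(1-k^2)U}$.

\subsection{The blue-shift weight}
For $0<\ell\leq1$ let $\gamma(\ell)=\int_{-1}^{-\ell}\Gamma(u,0)\,du$, and let $\gamma(\ell)=0$ for $\ell\geq1$. By \eqref{yeq}, $\gamma(|u|)=k^2U+y(U)$. Therefore
\[
\epsilon(\ell):=ke^{\gamma(\ell)}\min\{\ell,\ell^{-1}\}^\alpha\lesssim k,\qquad0\leq-\ell\gamma'(\ell)\lesssim k^2 .
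\]
For small $k$, both $\epsilon$ and $e^\gamma$ are thus slowly varying: between $\ell'\leq\ell$ they change at most by the factor $(\ell/\ell')^{1/20}$.

From now on $\ell=\max\{|u|,|v|\}$ and $\epsilon=\epsilon(\ell)$. We write
\[
\lambda=e^{-\gamma(\ell)+\sigma},\qquad H=e^{\gamma(\ell)}h_0'(v)+R,
\]
and consider the condition
\begin{equation}\label{ball}
\Big(\frac\ell{|v|}\Big)^{1/4}\Big(|\sigma|+\frac{|vR|}{\epsilon}\Big)\leq1 .
\end{equation}
For $v<0$, the solution of Section \ref{Sec:threshold} satisfies $|vh_0'|\lesssim k|v|^\alpha$. It also satisfies \eqref{ball}, with $O(k^2)$ on the right. This follows from \eqref{Fbound}, \eqref{apriori} and $e^{-x}\lesssim v/u$.

\begin{proposition}\label{exterior}
The solution extends to $\{v>0,\ -1\leq u\leq v\}$, and there the left-hand side of \eqref{ball} is $O(\epsilon^2)$. In the whole domain we have
\begin{equation}\label{extbounds}
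r\simeq\lambda\,(v-u),\qquad\mu\lesssim\epsilon^2,\qquad\log g\lesssim\epsilon(|u|)^2+\int_{|u|}^{\ell}\epsilon(\ell')^2\frac{d\ell'}{\ell'} .
\end{equation}
\end{proposition}
\begin{proof}
Keep $(\sigma,R)$ fixed for $v<0$. For $v>0$, let $(\sigma,R)$ be any continuous complex pair satisfying \eqref{ball}. Define a new pair by
\[
\lambda^{\rm new}=\exp\Big(-\int_{-1}^u\Gamma\,du'\Big),\qquad\lambda^{\rm new}H^{\rm new}=h_0'+\int_{-1}^u\lambda\Sigma\,du'.
\]

\textit{Step 1: Bounds on an outgoing cone.} By \eqref{ext} and \eqref{ball}, $|vH|\lesssim\epsilon$. For $u<0$ and $0<v\leq|u|$, the same two conditions give
\[
|h(u,v)-h(u,-v)|\leq e^{\gamma(|u|)}|h_0(v)-h_0(-v)|+\int_{-v}^v|R|\lesssim\epsilon .
\]
For $u\leq v'\leq v$ we therefore have
\[
|h(u,v)-h(u,v')|\lesssim\epsilon\,(\ell/|v'|)^{1/20}\big(1+\big|\log|v/v'|\big|\big).
\]
If $v'/v\in[\frac12,2]$, the left-hand side is also $O(\epsilon|v-v'|/|v|)$.

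Since $\gamma$ is non-increasing and slowly varying, $|\lambda(u,v')|\lesssim|\lambda(u,v)|$ and $|r|\simeq|\lambda|(v-u)$. Put
\[
t=\frac{v-u}\ell\leq2,\qquad J=1+\log\frac\ell{|v|},\qquad G=\Big(\frac\ell{|u|}\Big)^{1/8}.
\]
From $\theta=\frac1r\int_u^v\lambda(v')\big(h(v)-h(v')\big)dv'$ we obtain $|\theta|\lesssim\epsilon tJ$. This gives the bound on $|\log g|$ in \eqref{extbounds}, and hence $|g|\lesssim G$. Inserting these bounds into the definitions yields
\begin{equation}\label{GammaSigma}
|\Gamma|\lesssim\epsilon^2t\ell^{-1}G,\qquad|\partial_v\Gamma|+\epsilon^{-1}|\Sigma|\lesssim\epsilon^2\ell^{-2}J^3G .
\end{equation}

\textit{Step 2: Integration along an ingoing ray.} Let $v>0$. On the part $u'\leq-v$ of the ray we have $\ell'=|u'|\geq\ell$ and $G=1$. By \eqref{GammaSigma} and slow variation,
\[
|\Gamma(u',v)-\Gamma(u',0)|+\frac{v\,|\lambda\Sigma|(u',v)}{\epsilon\,|\lambda(u,v)|}\lesssim\epsilon^2\Big(\frac{\ell'}\ell\Big)^{1/5}\Big(\frac v{\ell'}\Big)^{1/2}\frac1{\ell'} .
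\]
The integral of the right-hand side over $\ell'\geq\ell$ is $O(\epsilon^2(v/\ell)^{1/2})$. The integral of $\Gamma(u',0)$ over this part is exactly $\gamma(\ell)$.

On the remaining part $|u'|\leq v$ we have $\ell'=\ell=v$ and $J=1$, and $\int G\,du'\lesssim v$. So $\Gamma$ and $v\lambda\Sigma/(\epsilon\lambda(u,v))$ both have integral $O(\epsilon^2)$ there. Altogether, the new pair satisfies \eqref{ball} with $O(\epsilon^2)$ on the right.

\textit{Step 3: The fixed point.} The supremum of the left-hand side of \eqref{ball} is a complete norm. Our map is holomorphic on the unit ball of this norm and takes values in a ball of radius $O(k^2)$. By Cauchy's estimate it is a contraction on the ball of radius $\frac12$. It preserves real pairs, so its fixed point is a real solution of \eqref{system}. Finally, \eqref{identities} gives $\mu\leq\frac1r\int\lambda\theta^2\lesssim\epsilon^2$.
\end{proof}

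\subsection{Proof of Theorem \ref{global}}
By \eqref{extbounds} there are no trapped surfaces. Write $\Omega^2=4\lambda_cg\lambda$. Note that $\int_1^\infty\epsilon^2\,d\ell/\ell=k^2/(2\alpha)\leq1$.

(1) Since $\phi$ is unbounded at $\mc O$, the development is the region $u<0$. We use the definition of incomplete null infinity in \cite{RS23}. One normalizes the ingoing null normal of $C_0$ against a geodesic generator of $C_0$. It then suffices to show that the ingoing null geodesics have uniformly bounded affine length.

The generator is $\Omega^{-2}\partial_v$, so this length is a constant multiple of
\[
\frac{1}{\Omega^2(-1,v)}\int_{-1}^0\Omega^2(u,v)\,du .
\]
We have $\Omega^2(-1,v)\geq4$ and $\lambda,\lambda_c\lesssim1$. By \eqref{extbounds}, $g\lesssim|u|^{-1/8}$ uniformly in $v$. The lengths are therefore bounded as $v\to\infty$.

(2) Now $\gamma(0^+)=\int_0^\infty\Gamma_\infty\,dU$ is finite. With constants depending on the data, we thus have $\epsilon(\ell)\simeq\min\{\ell,\ell^{-1}\}^\alpha$. Proposition \ref{exterior} gives a solution on the whole domain $-1\leq u\leq v$ with
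\[
\lambda\simeq1,\qquad g\simeq1,\qquad r\simeq v-u,\qquad\int_u^\infty|H|\,dv\lesssim1,\qquad\mu\lesssim\min\{\ell,\ell^{-1}\}^{2\alpha}.
\]
As $\ell\to0$, we have $\sigma=O(\epsilon^2)\to0$ and $g\to1$, and the variation of $h$ on $[u,v]$ tends to zero. By \eqref{GammaSigma}, $\Gamma\theta$ is integrable along ingoing rays with $v>0$. Hence $\lambda$, $\lambda_c$, $g$ and $\phi$ are continuous at $\mc O$ and across $u=0$. This proves the theorem.\qed

\end{document}
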